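\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\Q{\mathbf{Q}}
\def\cS{\mathcal{S}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\cU{\mathcal{U}}
\def\en{\mathsf{e}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{\textit{Step #1.}}\ }

\title[The classical limit of the quantum Mabuchi path integral]{The Classical Limit of the Quantum Mabuchi Path Integral in the Entire Subcritical Regime}
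\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the large coupling limit of the Mabuchi--Liouville path integral of Lacoin, Rhodes and Vargas, at fixed area and for every fixed subcritical parameter $\gamma$. The random volume form satisfies a large deviation principle whose rate function is the classical Mabuchi K-energy, and the random metric converges to the metric of constant scalar curvature. This holds on all closed surfaces of positive genus and, in any dimension, in every K\"ahler class containing a unique such metric. The main step is a Sanov theorem for Gaussian multiplicative chaos weighted by its derivative.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed connected Riemannian manifold of dimension $d$, with volume measure $dx$ of total mass one. We call a centered Gaussian field $X$ on $\Sigma$ \emph{admissible} if its covariance is a positive definite pseudodifferential operator $G$ such that, for some $\delta\in(0,1]$,
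\[
G-c_d(1-\Delta)^{-d/2}\in\Psi^{-d-\delta}(\Sigma),\qquad c_d\coloneqq(2\pi)^d/|\mathbb S^{d-1}|.
\]
Such a field is log-correlated: $G(x,y)+\ln\dist(x,y)$ tends to a smooth function $\kappa(x)$ as $y\to x$. The basic example is the Gaussian free field on a surface, plus an independent Gaussian constant.

Fix $\gamma\in(0,\sqrt{2d})$. The \emph{Gaussian multiplicative chaos} (GMC) of $X$ and the \emph{derivative chaos} are, informally,
\[
M(dx)=\lim_{\epsilon\to0}\epsilon^{\gamma^2/2}e^{\gamma X_\epsilon(x)}dx,\qquad D(dx)=\frac{\partial}{\partial\gamma}M(dx).
\]
Precise definitions are given in \S\ref{sec-def}. We set
\[
\theta\coloneqq\frac{\gamma^2}{2d},\qquad\vartheta\coloneqq\frac{\theta}{1-\theta},\qquad
\mu\coloneqq\frac{M}{M(\Sigma)},\qquad
\cS\coloneqq\frac1{1-\theta}\Bigl(\frac{\gamma D(\Sigma)}{M(\Sigma)}-\ln M(\Sigma)\Bigr).
\]
Neither $\mu$ nor $\cS$ changes when a constant is added to $X$. If $X$ were a function, the last bracket would be the relative entropy $\Ent(\mu)$ of $\mu$ with respect to $dx$. In fact $\mu$ is singular, and the \emph{quantum entropy} $\cS$ is a renormalized quantity that is unbounded below. To accommodate the curvature term of Liouville theory, we also fix $\alpha\ge0$ and let $\Q$ be the probability measure proportional to $M(\Sigma)^{-\alpha}\P$.

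Suppose next that $(\Sigma,\omega)$ is K\"ahler, of complex dimension $n=d/2$. Write $\omega_\varphi=\omega+i\partial\bar\partial\varphi$ and $\MA(\varphi)=\omega_\varphi^n/\mathsf V$, where $\mathsf V=\int\omega^n$. A probability measure $\nu$ of finite energy equals $\MA(\varphi_\nu)$ for a potential $\varphi_\nu$ that is unique up to a constant. It thus defines a possibly singular K\"ahler metric in the class $[\omega]$ (see \S\ref{sec-kahler}). Its \emph{Mabuchi K-energy} is $\cK(\nu)\coloneqq\Ent(\nu)+\cJ(\nu)$, where, with $\varphi=\varphi_\nu$ and $\bar S=n\mathsf V^{-1}\int\Ric(\omega)\wedge\omega^{n-1}$,
\[
\cJ(\nu)\coloneqq\frac{\bar S}{(n+1)\mathsf V}\sum_{j=0}^n\int\varphi\,\omega_\varphi^j\wedge\omega^{n-j}
-\frac1{\mathsf V}\sum_{j=0}^{n-1}\int\varphi\,\Ric(\omega)\wedge\omega_\varphi^j\wedge\omega^{n-1-j}.
\]
We put $\cK(\nu)=\infty$ whenever $\Ent(\nu)=\infty$. The critical points of $\cK$ are the constant scalar curvature K\"ahler (cscK) metrics. The \emph{quantum Mabuchi measure} with coupling $\beta>0$ is
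\begin{equation}\label{eq-gibbs}
d\Q_\beta\coloneqq\frac1{\mathcal Z_\beta}\,e^{-\beta(\cS+\cJ(\mu))}\,d\Q .
\end{equation}
For the free field on a surface of constant curvature and genus $\mathbf h\ge2$, with $\alpha=(1+4/\gamma^2)(\mathbf h-1)$, this is the path integral of Lacoin, Rhodes and Vargas~\cite{LRV22} at fixed area. Their coupling constant is $\beta/2$.

Our main theorem identifies the limit $\beta\to\infty$. Measures carry the weak topology, and $I(\nu,\nu')\coloneqq\int(\varphi_\nu-\varphi_{\nu'})\,d(\nu'-\nu)$ is Aubin's quasi-distance.

\begin{theorem}\label{thm-main}
Let $\gamma\in(0,\sqrt{2d})$. Assume that $[\omega]$ contains a unique cscK metric, and let $\nu_*$ be its normalized volume form. Then $\mu$ has finite energy a.s., $\mathcal Z_\beta<\infty$ for all $\beta>0$, and the following hold as $\beta\to\infty$.
\begin{enumerate}[label=(\roman*)]
\item Under $\Q_\beta$, the measure $\mu$ satisfies the large deviation principle with speed $\beta$ and good rate function $\cK-\min\cK$.
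\item Under $\Q_\beta$, we have $\mu\to\nu_*$ and $I(\mu,\nu_*)\to0$ in probability.
\item With a constant $\mathfrak c$ depending only on $d$ and $\gamma$,
\[
\ln\mathcal Z_\beta=\vartheta\beta\ln\beta+(\mathfrak c-\min\cK)\beta+o(\beta).
\]
\end{enumerate}
\end{theorem}

The hypothesis holds on every surface of positive genus, in the canonical class when the canonical bundle is ample, and in every K\"ahler class of a Calabi--Yau manifold.

The probabilistic content of Theorem~\ref{thm-main} is the following analogue of Sanov's theorem, which needs no complex structure.

\begin{theorem}\label{thm-sanov}
Let $d\ge1$, $\gamma\in(0,\sqrt{2d})$, and let $X$ be admissible. For every $f\in C(\Sigma)$,
\begin{equation}\label{eq-sanov}
\lim_{\beta\to\infty}\Bigl(\frac1\beta\ln\E_\Q\bigl[e^{-\beta\cS+\beta\mu(f)}\bigr]-\vartheta\ln\beta\Bigr)=\mathfrak c+\ln\int e^f\,dx .
\end{equation}
Under the probability measure proportional to $e^{-\beta\cS}\Q$, the measure $\mu$ satisfies the large deviation principle with speed $\beta$ and rate function $\Ent$.
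\end{theorem}

\begin{remark}\label{rmk-converse}
The path integral also detects the hypothesis of Theorem~\ref{thm-main}. The class $[\omega]$ contains a unique cscK metric if and only if, for some $p>1$,
\[
\ln\E_\Q\bigl[e^{-\beta(\cS+p\cJ(\mu))}\bigr]\le\vartheta\beta\ln\beta+O(\beta)\qquad\text{as }\beta\to\infty.
\]
This is proved at the end of \S\ref{sec-kahler}.
\end{remark}

\subsection{Motivations and related works}
The K-energy entered two-dimensional gravity as an effective action for massive matter~\cite{FKZ12,BFK14}. Ferrari, Klevtsov and Zelditch~\cite{FKZ13} proposed to study random K\"ahler metrics weighted by it. Lacoin, Rhodes and Vargas~\cite{LRV22} constructed such a path integral on hyperbolic surfaces for $\gamma<1$. They found that the expected Weyl anomaly forces the factor $(1-\gamma^2/4)^{-1}$ in front of the entropy.

Their restriction on $\gamma$ came from the left tail of $D$, for which they conjectured the order $\exp(-\Theta(y^{2d/\gamma^2}))$. For the Gaussian branching random walk, this order was proved by Bonnefont and Vargas~\cite{BV23} in the $L^4$ regime, and by Chen, Huang and Ma~\cite{CHM25} for all subcritical parameters. The latter result, in its form that is uniform in the starting point, is an input of this paper. Derivatives of GMC are also studied in~\cite{Jeg26}, and Liouville measures on higher-dimensional manifolds in~\cite{DHKS24}.

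Tail bounds serve to show that the path integral exists. The next question is whether it quantizes the right classical problem. This is not a case of Laplace's method: for every $\beta$, the measure $\Q_\beta$ lives on singular volume forms of infinite K-energy, and the quantum action has no minimum. Theorem~\ref{thm-main} gives a positive answer. It also explains the factor $(1-\theta)^{-1}$ in a second way, since this is the factor that gives the entropy coefficient one in the rate function.

Two earlier lines of work are close to ours. The semiclassical limit of Liouville theory~\cite{LRV19} produces constant curvature metrics by letting $\gamma\to0$. There the randomness disappears at all scales, whereas here $\gamma$ stays fixed. Berman~\cite{Ber17} obtained the K-energy as the rate function of canonical point processes, and thereby constructed K\"ahler--Einstein metrics of negative curvature. In his model the entropy comes from the classical Sanov theorem. A link between lower deviations of GMC and a free energy appears in~\cite{BOW24} for the sinh-Gordon model.

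We do not compute $\mathfrak c$, and we do not treat the fluctuations of $\mu$ around $\nu_*$.

\subsection{Proof ideas}
We first replace the ratio in $\cS$ by the local functional
\begin{equation}\label{eq-H}
H(a,b)\coloneqq\int_\Sigma a\,e^{b}\,(\gamma\,dD+b\,dM),\qquad a,b\in C(\Sigma),\quad a\ge0.
\end{equation}
It is a renormalization of $\int aV(b+\gamma X)\,dx$, where $V(z)\coloneqq ze^z$. Flattening the field down to scale $\epsilon$ costs $\epsilon^{-d}$ per unit volume and lowers $H$ by about $a\epsilon^{-\gamma^2/2}$. Optimizing in $\epsilon$ suggests that, for large $a$,
\[
\ln\E\bigl[e^{-H(a,b)}\bigr]\approx\Lambda\int a^{1/(1-\theta)}\,dx .
\]
We prove this with an exact constant $\Lambda$ that depends neither on $\Sigma$ nor on $X$. Taking $a$ proportional to $e^{(1-\theta)f}$ then produces the term $\int e^f$ in~\eqref{eq-sanov}.

For the proof we write $\ln\E[e^{-H}]$ as a stochastic control problem, as in the variational method of Barashkov and Gubinelli~\cite{BG20}, and compare it with the same problem on a large flat cube. There are two obstacles. First, $V$ grows exponentially at $+\infty$, so gluing good controls from neighboring cubes could be very expensive. We only make modifications that lower the field, and use
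\begin{equation}\label{eq-mono}
V(z-w)\le e^{-w}V(z),\qquad z\in\R,\ w\ge0,
\end{equation}
one scale at a time. Second, $V$ vanishes at $-\infty$, so the field is not confined. We find a scale at which the optimal control spends little energy. At that scale, most cubes either have a flat background or contribute nothing.

Finally, $\cJ$ is not weakly continuous and may compete with the entropy. We show that $\cS$ obeys the Donsker--Varadhan inequality for $e^{N}$ test functions at once, with a loss of only $O(\ln N)$. Bergman kernels provide test families small enough to control all K\"ahler potentials.

\smallskip
\noindent\textbf{Outline of the paper.}
In \S\ref{sec-pressure} we state the result on $H$ and reduce it to a microscopic statement. Its lower and upper bounds are proved in \S\ref{sec-lower} and \S\ref{sec-upper}. The two theorems are deduced in \S\ref{sec-proofs}. The appendix contains the proofs of two analytic lemmas.

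\subsection{Notation convention}
We write $|A|$ for the volume of a set, $\nu(f)=\int f\,d\nu$, and $\ln^+=\max(\ln,0)$. The volume of $\Sigma$ is arbitrary in \S\ref{sec-pressure}--\ref{sec-upper}. We fix a number $q\in(\gamma^2/2,d)$. Constants $C$ may change from line to line and depend on $\Sigma$, $X$, $\gamma$ and $\alpha$. Dependence on the auxiliary parameters $\eta$ and $R$ is shown by a subscript.

\section{The pressure of the derivative chaos}\label{sec-pressure}

\subsection{Definitions and statement}\label{sec-def}
The operator $G$ is a bijection of $C^\infty(\Sigma)$, so every smooth function is a Cameron--Martin shift. In the spirit of Shamov~\cite{Sha16}, for $f\in C(\Sigma)$ we define $M(f)$ and $D(f)$ as the functionals of $X$, lying in $L^p$ for some $p>1$, such that for all smooth $h$,
\begin{equation}\label{eq-def}
\begin{aligned}
\E[M(f)(X+h)]&=\int f\,e^{\gamma h+\gamma^2\kappa/2}\,dx,\\
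\E[D(f)(X+h)]&=\int f\,(h+\gamma\kappa)\,e^{\gamma h+\gamma^2\kappa/2}\,dx .
\end{aligned}
\end{equation}
They are unique, because Cameron--Martin densities span a dense subspace of the dual of $L^p$. Existence is checked in \S\ref{sec-star}. Any mollification with variance $\ln(1/\epsilon)+\kappa+o(1)$ that converges in $L^p$ has these limits. The measure $M$ is the usual GMC. In particular $M(\Sigma)$ has negative moments of all orders~\cite{BP25}.

For $N\ge1$ let
\[
P_N(a,b)\coloneqq\frac1N\ln^+\E\bigl[e^{-H(N^{1-\theta}a,\,b)}\bigr].
\]

\begin{proposition}\label{prop-pressure}
There is $\Lambda=\Lambda(d,\gamma)\in(0,\infty)$ such that, for every admissible field and all smooth $a>0$ and $b$,
\[
\lim_{N\to\infty}P_N(a,b)=\lim_{N\to\infty}\sup_{c\in\R}P_N(a,b+c)=\Lambda\int a^{1/(1-\theta)}\,dx .
\]
\end{proposition}

For $a=1$ and $b=0$, Kasahara's Tauberian theorem turns this into $-\ln\P(D(\Sigma)<-y)\sim \mathrm{const}\cdot y^{2d/\gamma^2}$, in agreement with the conjecture of~\cite{LRV22}. What matters for us is the exact dependence on the function $a$.

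\subsection{Fields with a scale decomposition}\label{sec-star}
Fix a smooth radial $k\ge0$ on $\R^d$, supported in the unit ball, with $\int k^2=1$. For small $r$, let $K^{(r)}$ be the operator on $\Sigma$ with kernel
\[
k(\dist(x,y)/r)\big/\|k(\dist(x,\cdot)/r)\|_2 .
\]
Let $(r_t)_{t\ge0}$ be continuous, positive and small, with $e^tr_t\to\lambda\in(0,\infty)$. Put $K_t\coloneqq K^{(r_t)}$ and
\[
X_t\coloneqq\int_0^tK_s\,dW_s ,
\]
where $W$ is a cylindrical Brownian motion on $L^2(\Sigma)$ with filtration $(\cF_t)$. If the limit $X_\infty$ is admissible, we call it a \emph{$\star$-field}.

Each $t\mapsto X_t(x)$ is a standard Brownian motion. The kernels are nonnegative, and
\begin{equation}\label{eq-K}
\|\nabla^iK_t\|_{L^p\to L^p}\le C_ie^{(i-d/2)t},\qquad 1\le p\le\infty,\quad i\ge0.
\end{equation}
Substituting $t=\ln(\lambda/\dist(x,y))+s$ in the covariance shows, by dominated convergence, that $\kappa\equiv\kappa_0+\ln\lambda$, where
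\[
\kappa_0\coloneqq\int_\R\bigl((k*k)(e^s)-\mathbf 1_{s<0}\bigr)\,ds
\]
depends only on $k$.

The next lemma is proved in Appendix~\ref{app-fields}. Part~(a) adapts the decompositions of~\cite{JSW19,AJJ22} to manifolds.

\begin{lemma}\label{lem-fields}
\begin{enumerate}[label=(\alph*)]
\item For every admissible $X$ there are $\star$-fields $X^\pm$ such that $X=X^-+\Xi^-$ and $X^+=X+\Xi^+$ in law. In each sum the terms are independent, and $\Xi^\pm$ is a continuous centered Gaussian field.
\item For a $\star$-field, $G_{>t}\coloneqq\int_t^\infty K_sK_s^*\,ds$ is an automorphism of $C^\infty(\Sigma)$. For smooth $\phi$, the function $u_s\coloneqq\mathbf 1_{s>t}K_s^*G_{>t}^{-1}\phi$ satisfies
\[
\int K_su_s\,ds=\phi,\qquad\int\|u_s\|_2^2\,ds\le Ce^{dt}\sum_{i\le d}e^{-2it}\|\nabla^i\phi\|_2^2 .
\]
\end{enumerate}
\end{lemma}

We can now construct $M$ and $D$. For a $\star$-field, consider the martingales
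\[
M_t(dx)=e^{\gamma X_t-\gamma^2(t-\kappa)/2}dx,\qquad D_t=(X_t-\gamma(t-\kappa))M_t .
\]
Given $\cF_j$, their increments over $[j,j+1]$ are centered and have range of dependence $Ce^{-j}$. The von Bahr--Esseen inequality gives, for $p\in(1,2]$,
\begin{equation}\label{eq-Lp}
\E|D_{j+1}(f)-D_j(f)|^p\le C\|f\|_\infty^p(1+j)^pe^{-(p-1)(d-p\gamma^2/2)j},
\end{equation}
and likewise for $M_j$. So both martingales converge in $L^p$ for $p$ close to $1$.

Shift $dW$ by a deterministic $u_t\,dt$ such that $\int_0^tK_su_s\,ds$ converges uniformly to a smooth $h$. The limits then have the means in~\eqref{eq-def}, which depend on $u$ only through $h$. Their conditional expectations given $X$ have the same means, as one sees by taking $u=K^*G^{-1}h$. Hence the limits are functionals of $X$, and they are $M(f)$ and $D(f)$.

For a general admissible $X$, take conditional expectations given $X$ of the chaos of $X^+$, and adjust for the change in $\kappa$. This gives variables satisfying~\eqref{eq-def}. Comparing means under shifts of both summands also gives
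\begin{equation}\label{eq-shift}
H_{X+\Xi}(a,b)=H_X(a,b+\gamma\Xi)
\end{equation}
for either sum in Lemma~\ref{lem-fields}(a), and for any smooth deterministic $\Xi$.

\subsection{Controls and stability}
A \emph{control} is a progressively measurable $L^2$-valued process $u$ with
\[
\|u\|^2\coloneqq\E\int\|u_t\|_2^2\,dt<\infty .
\]
For a functional $F$ of $W$, write $F^u$ for its value when $dW$ is replaced by $dW+u_t\,dt$. If $F$ is bounded below and has all moments, the Bou\'e--Dupuis formula~\cite{BD98,Ust14,BG20} states that
\begin{equation}\label{eq-BD}
-\ln\E[e^{-F}]=\inf_u\Bigl(\E[F^u]+\tfrac12\|u\|^2\Bigr).
\end{equation}
The inequality ``$\le$'' comes from Girsanov's theorem and the entropy inequality. It remains true conditionally, and for controls adapted to a larger filtration in which $W$ is a Brownian motion.

At a fixed point $x$, a control adds the drift $v_t=K_tu_t(x)$ to $X_t(x)$. By~\eqref{eq-K},
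\begin{equation}\label{eq-drift}
\E\iint e^{dt}v_t^2\,dx\,dt\le C\|u\|^2 .
\end{equation}
This leads to a one-dimensional problem, which we solve with the branching random walk.

\begin{lemma}\label{lem-1d}
For each $\eta>0$ there is a bounded function $g_\eta\ge0$, vanishing at $\pm\infty$, with the following property. Let $B$ be a Brownian motion, let $v$ be progressive and square integrable, and set
\[
dZ_t=\gamma\,dB_t+(\gamma v_t-\gamma^2)\,dt,\qquad Y_t\coloneqq e^{\gamma^2t/2}V(Z_t).
\]
Then for $t\le T$,
\[
\E\Bigl[Y_T+\eta e^{\gamma^2t/2}\int_t^Te^{q(s-t)}v_s^2\,ds\Bigm|\cF_t\Bigr]\ge-e^{\gamma^2t/2}g_\eta(Z_t).
\]
\end{lemma}

\begin{proof}
By a time shift we may take $t=0$. Put $t_0\coloneqq(\ln2)/q$. The process $Y$ is a martingale while $v=0$, so after extending $v$ by zero we may assume $T=Jt_0$ with $J$ an integer. Let $\psi_J\coloneqq e^{\gamma^2T/2}V$, and define backwards
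\[
\psi_j(z)\coloneqq-2^{j+1}\eta\,\ln\E\exp\Bigl(-\frac{\psi_{j+1}(z+\gamma B_{t_0}-\gamma^2t_0)}{2^{j+1}\eta}\Bigr).
\]
The inequality in~\eqref{eq-BD} gives
\[
\E\Bigl[\psi_{j+1}(Z_{(j+1)t_0})+2^j\eta\int_{jt_0}^{(j+1)t_0}v_s^2\,ds\Bigm|\cF_{jt_0}\Bigr]\ge\psi_j(Z_{jt_0}).
\]
Since $2^j\le e^{qs}$ on this interval, it suffices to prove $\psi_0\ge-g_\eta$.

Consider the binary Gaussian branching random walk at inverse temperature $\beta_0\coloneqq\gamma\sqrt{t_0}$. It is subcritical, because $\beta_0<\sqrt{2\ln2}$. Let $\mathsf W_j$ and $\mathsf D_j$ be its additive and derivative martingales. The branching property unfolds the recursion into
\[
e^{-\psi_0(z)/\eta}=\E\bigl[e^{-U_J(z)/\eta}\bigr],\qquad U_J(z)\coloneqq e^z(\beta_0\mathsf D_J+z\mathsf W_J).
\]
Both martingales converge in $L^1$. By Jensen's inequality we may therefore take
\[
g_\eta(z)\coloneqq\eta\ln^+\E\bigl[e^{-U_\infty(z)/\eta}\bigr].
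\]
By~\cite[Theorem~1.1 and Remark~1.3]{CHM25},
\[
\sup_z\P(U_\infty(z)<-y)\le C\exp\bigl(-y^{2\ln2/\beta_0^2}/C\bigr),\qquad y\ge1 .
\]
The exponent exceeds one, so $e^{-U_\infty(z)/\eta}$ is bounded in $L^2$ uniformly in $z$. Almost surely, $U_\infty(z)\to0$ as $z\to-\infty$. Also $U_\infty(z)\to+\infty$ as $z\to+\infty$, because $\mathsf W_\infty>0$. The stated properties of $g_\eta$ follow.
\end{proof}

\begin{lemma}\label{lem-stab}
For every admissible field and all continuous $a\ge0$ and $b$,
\[
\ln\E\bigl[e^{-H(a,b)}\bigr]\le C\int(1+a)^{1/(1-\theta)}\,dx ,
\]
with $C$ independent of $a$ and $b$.
\end{lemma}

\begin{proof}
For a $\star$-field, $H(a,b)$ is the limit of the martingale
\begin{equation}\label{eq-HT}
H_T=\int a\,e^{\gamma^2(T-\kappa)/2}\,V\bigl(b+\gamma X_T-\gamma^2(T-\kappa)\bigr)\,dx .
\end{equation}
At each $x$, apply Lemma~\ref{lem-1d} at the time $t$ defined by $e^{d(1-\theta)t}=1+a(x)$. Then $ae^{\gamma^2t/2}\le e^{dt}$, and $e^{dt+q(s-t)}\le e^{ds}$ for $s\ge t$. With~\eqref{eq-drift} and a small $\eta$, we get for large $T$
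\[
\E[H_T^u]+\tfrac12\|u\|^2\ge-C\int(1+a)^{1/(1-\theta)}\,dx .
\]
Now use~\eqref{eq-BD} and Fatou's lemma.

For a general field, let $\sigma^2(x)$ be the variance of $\Xi^+(x)$. By~\eqref{eq-shift}, $H_X(a,b)$ is the conditional expectation given $X$ of $H_{X^+}(ae^{\gamma^2\sigma^2/2},b-\gamma^2\sigma^2)$. Jensen's inequality concludes the proof.
\end{proof}

\subsection{Reduction to microscopic units}\label{sec-micro}
Let $X$ be a $\star$-field and $b$ a constant. Define $\tau$ by $(e^\tau/\lambda)^d=Ne^{-d\vartheta\kappa_0}$. Multiply all distances by $e^\tau/\lambda$, and move the origin of time to $\tau$. The dilated manifold $\Sigma_\tau$ has volume $Ne^{-d\vartheta\kappa_0}|\Sigma|$, and time runs over $[-\tau,\infty)$.

The estimates~\eqref{eq-K}, \eqref{eq-drift} and Lemma~\ref{lem-fields}(b) keep their form, with constants independent of $\tau$. As $\tau\to\infty$, the range of $K_t$ is $e^{-t}(1+o(1))$, uniformly for $t$ bounded below. By~\eqref{eq-HT}, the variable $H(N^{1-\theta},b)$ equals
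\[
H^c\coloneqq\lim_{T\to\infty}\int_{\Sigma_\tau}Y_T\,dx,\qquad Y_t\coloneqq e^{\gamma^2t/2}V(Z_t),\qquad Z_t\coloneqq c+\gamma X_t-\gamma^2t,
\]
where $c=b-\gamma^2(\tau-\kappa)$. For $T\ge0$ and any $\cF_0$-measurable set $A$, Lemma~\ref{lem-1d} and~\eqref{eq-drift} give
\begin{equation}\label{eq-local}
\E\int_AY_T^u\,dx\ge-\E\int_Ag_\eta(Z_0^u)\,dx-C\eta\|u\|^2 .
\end{equation}

The \emph{flat model} is the same construction on $\R^d$, with kernels $e^{dt/2}k(e^t(x-y))$. For integers $R\ge10$ and $\ell\ge1$, set
\[
L\coloneqq e^\ell,\qquad Q\coloneqq[0,RL]^d,\qquad Q^+\coloneqq[-4L,(R+4)L]^d,
\]
and $\|h\|_L\coloneqq\max_{i\le d}L^i\|\nabla^ih\|_\infty$. Start the flat model at time $-\ell$ from $Z_{-\ell}=h\in C^\infty(Q)$, and let $H_Q(h)\coloneqq\lim_T\int_QY_T\,dx$. Define
\[
p(R,\ell)\coloneqq\sup_{\|h\|_L\le L^{d/2}/R}\frac{\ln^+\E[e^{-H_Q(h)}]}{|Q|},\qquad
\Lambda_0\coloneqq\limsup_{R\to\infty}\limsup_{\ell\to\infty}p(R,\ell).
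\]
Inequality~\eqref{eq-local} also holds in the flat model, so $p(R,\ell)\le C$.

\begin{proposition}\label{prop-micro}
We have $\Lambda_0>0$ and
\[
\liminf_{\tau\to\infty}\frac{\ln\E[e^{-H^0}]}{|\Sigma_\tau|}\ \ge\ \Lambda_0\ \ge\ \limsup_{\tau\to\infty}\sup_{c\in\R}\frac{\ln\E[e^{-H^c}]}{|\Sigma_\tau|}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop-pressure} admitting Proposition~\ref{prop-micro}]
We use H\"older's inequality in the form
\begin{equation}\label{eq-holder}
\ln\E[e^{F+F'}]\le(1-2\eta)\ln\E[e^F]+\eta\ln\E[e^{2F}]+\eta\ln\E[e^{F'/\eta}],\qquad0<\eta<\tfrac12 .
\end{equation}
Together with Lemma~\ref{lem-stab}, it gives two estimates in which $C$ depends on $a$ only through an upper bound:
\begin{align}
P_N(a,b)&\le P_N(a',b)+C\eta&&\text{if }0\le a'\le a\le a'+\eta,\label{eq-conta}\\
P_N(a,b+\gamma\phi)&\le P_N(a,b)+C\eta+\frac{\langle\phi,G^{-1}\phi\rangle}{\eta N}&&\text{if $\phi$ is smooth}.\label{eq-contb}
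\end{align}
In the first, $F'=-H(N^{1-\theta}(a-a'),b)$. In the second, $e^{F'}$ is the Cameron--Martin density of $\phi$.

By~\eqref{eq-contb}, we may change $b$ by a fixed smooth function or by a constant of order $\ln N$ without affecting the limits. So Proposition~\ref{prop-micro} proves the claim for $\star$-fields and $a=1$, with $\Lambda=\Lambda_0e^{-d\vartheta\kappa_0}$.

Next let $X'=X+\Xi$ be either sum in Lemma~\ref{lem-fields}(a). The event $\|\gamma\Xi\|_\infty\le\epsilon$ has positive probability. On this event, \eqref{eq-shift} and $M\ge0$ give
\[
H_{X'}(1,b)\le H_X(e^{\gamma\Xi-\epsilon},b+\epsilon).
\]
Hence, by~\eqref{eq-conta} and uniformly in $b$,
\[
P_N^{X}(1,b+\epsilon)\le P_N^{X'}(1,b)+C\epsilon+o(1).
\]
Applying this to $(X^-,X)$ and to $(X,X^+)$ proves the claim for every admissible field when $a=1$.

Finally, multiply the metric by $e^{2\sigma}$, where $e^{d(1-\theta)\sigma}=a$. The field remains admissible, $dx$ becomes $a^{1/(1-\theta)}dx$, and $\kappa$ becomes $\kappa+\sigma$. By~\eqref{eq-def}, the functional $H(a,b)$ for the old metric is $H(1,b-\gamma^2\sigma)$ for the new one. This gives the general case.
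\end{proof}

Both bounds in Proposition~\ref{prop-micro} use the following tiling. Fix $R$ and $\ell$. For large $\tau$ there are normal coordinate maps $\psi_i$ into $\Sigma_\tau$ such that the sets $Q_i^+\coloneqq\psi_i(Q^+)$ are disjoint, and the sets $Q_i\coloneqq\psi_i(Q)$ cover all but a fraction $C/R$ of $\Sigma_\tau$. To find them, cover most of $\Sigma$ by finitely many disjoint, nearly isometric charts, and place the origins of the $\psi_i$ on a grid in each chart.

We transport noises and controls by $\psi_i$, multiplying by the square root of the Jacobian. This preserves white noise and $L^2$ norms. In these coordinates, as $\tau\to\infty$, the metric converges smoothly to the flat one. The kernel of $K_t$ converges uniformly to the flat kernel for $t$ in any bounded interval. Both convergences are uniform in $i$.

\section{Lower bound for the pressure}\label{sec-lower}

\begin{proof}[Proof of Proposition~\ref{prop-micro}: Lower bound]
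We build a control in four steps.

\step1 We first steer the coarse field to a prescribed profile. Let $\mathbf h$ be a smooth function on $\Sigma_\tau$, and let $\mathbf u$ be a control on $[-\ell,T]$ that is bounded above. Let $\tilde Z,\tilde Y$ be the processes started from $\tilde Z_{-\ell}=\mathbf h$ and controlled by $\mathbf u$. We claim that
\begin{equation}\label{eq-steer}
-\ln\E[e^{-H^0}]\le\E\int_{\Sigma_\tau}\tilde Y_T\,dx+\frac12\Bigl(\|\mathbf u\|+C|\Sigma_\tau|^{1/2}L^{-d/2}(\|\mathbf h\|_L+\ell)\Bigr)^2 .
\end{equation}

For each integer $j\ge\ell$, use Lemma~\ref{lem-fields}(b) from time $-j$ onwards to cancel the layer $X_{-j}-X_{-j-1}$. Here $X_t=0$ for $t\le-\tau$. The $i$-th derivatives of this layer have variance at most $Ce^{-2ij}$, so the control has norm at most $C|\Sigma_\tau|^{1/2}e^{-dj/2}$. From time $-\ell$ onwards, also add the shift $(\mathbf h-\gamma^2\ell)/\gamma$. The sum $u'$ of these controls has norm bounded by the second term in the bracket of~\eqref{eq-steer}.

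Under $\mathbf u+u'$, the field at time $T'\ge T$ is $\tilde Z_{T'}+\epsilon_{T'}$, where $\epsilon_{T'}=-\gamma\int_{T'}^\infty K_tu_t'\,dt$. This error is $\cF_{-\ell}$-measurable. By~\eqref{eq-K}, it is bounded by $e^{-dT'}$ times a variable with Gaussian tails. The martingale property and dominated convergence give
\[
\E\int Y_{T'}^{\mathbf u+u'}\,dx=e^{\gamma^2T/2}\,\E\int V(\tilde Z_T+\epsilon_{T'})\,dx\ \xrightarrow[T'\to\infty]{}\ \E\int\tilde Y_T\,dx .
\]
Also $\E[e^{-H^0}]\ge\E[\exp(-\int Y_{T'}\,dx)]$ by Jensen's inequality. So~\eqref{eq-BD} yields~\eqref{eq-steer}.

With $\mathbf h=-1$ and $\mathbf u=0$, the right side of~\eqref{eq-steer} is at most
\[
|\Sigma_\tau|\bigl(-e^{-1}L^{-\gamma^2/2}+C\ell^2L^{-d}\bigr),
\]
which is negative for large $\ell$. Thus the lower limit in Proposition~\ref{prop-micro} is positive. Once the upper bound is proved, this gives $\Lambda_0>0$. From now on we may assume $p(R,\ell)>0$.

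\step2 We work in the flat model with the noise on $Q^+$. By Fatou's lemma and~\eqref{eq-BD}, we can choose $h$ with $\|h\|_L\le L^{d/2}/R$, an integer $T\ge1$ and a control $u$ on $[-\ell,T]$ such that
\begin{equation}\label{eq-nearopt}
\E\int_QY_T^u\,dx+\tfrac12\|u\|^2\le-|Q|\,p(R,\ell)+1 .
\end{equation}
By~\eqref{eq-local}, $\|u\|^2\le C|Q|$. We may assume that $u_t(y)=0$ when $\dist(y,Q)>e^{-t}$, since these values do not affect $Q$.

We now lower $h$ and $u$. Let $Q^{(j)}$ be the set of points at distance at least $jL$ from $\R^d\setminus Q$. Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to one on $Q^{(2)}$, supported in $Q^{(1)}$, and with $\|\chi\|_L\le C$. Put
\[
\tilde h\coloneqq\chi h-(1-\chi)\frac{L^{d/2}}R,\qquad
\tilde u_t\coloneqq u_t\wedge\bar u_t,\qquad
\bar u_t\coloneqq\begin{cases}L^d\,\mathbf 1_{Q^{(1)}},&t<0,\\ L^{d/4}e^{(q-d/2)t},&t\ge0.\end{cases}
\]
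Then $\tilde h\le h$ on $Q$, $\|\tilde h\|_L\le CL^{d/2}/R$, and $\|\tilde u\|\le\|u\|$. Let $\tilde Y$ be the process associated with $(\tilde h,\tilde u)$. We claim that for every $\eta>0$,
\begin{equation}\label{eq-inside}
\E\int_Q\tilde Y_T\,dx\le\E\int_QY_T^u\,dx+|Q|\bigl(C\eta+C_\eta R^{-1}+C_\eta L^{-d/4}\bigr).
\end{equation}

Fix $x\in Q$. For $0\le j\le T$, let $Z^{(j)},Y^{(j)}$ be the values at time $T$ when we start from $h$, use $u$ before time $j$, and use $\tilde u$ afterwards. Let $Z^{(-1)},Y^{(-1)}$ correspond to $(\tilde h,\tilde u)$. The difference $w_j\coloneqq Z^{(j)}-Z^{(j-1)}$ is $\cF_j$-measurable. It is nonnegative because the kernels are. By~\eqref{eq-mono},
\[
Y^{(j-1)}-Y^{(j)}\le-(1-e^{-w_j})Y^{(j)} .
\]
Condition on $\cF_j$ and apply Lemma~\ref{lem-1d}. With $\tilde v_t=K_t\tilde u_t(x)$, we get
\[
\E[Y^{(j-1)}-Y^{(j)}]\le C_\eta e^{\gamma^2j/2}\,\E[w_j\wedge1]+\eta\,\E\int_j^Te^{qt}\tilde v_t^2\,dt .
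\]
Sum over $j$ and integrate over $Q$. Since $(1+t)e^{qt}\le Ce^{dt}$, the last terms contribute at most $C\eta|Q|$ by~\eqref{eq-drift}.

Wherever $\bar u>0$, we have $u-\tilde u\le u^2/\bar u$. By~\eqref{eq-K} with $p=1$, for $j\ge1$,
\[
\E\int_Qw_j\,dx\le CL^{-d/4}e^{-qj}|Q| .
\]
In the same way,
\[
\E\int_Q(w_0\wedge1)\,dx\le|Q\setminus Q^{(2)}|+CL^{-d/2}|Q| .
\]
As $q>\gamma^2/2$, the sum over $j$ converges, and~\eqref{eq-inside} follows.

\step3 Let $x\in Q^+\setminus Q$. The drift $\tilde v_t(x)$ is nonpositive for $t<0$, and at most $CL^{d/4}e^{-(d-q)t}$ for $t\ge0$. It vanishes after time $t_x\coloneqq\ln^+(2/\dist(x,Q))$. Put
\[
z\coloneqq-L^{d/2}/R+CL^{d/4},
\]
which is negative for large $\ell$. The positive part $V_+$ is nondecreasing. So with $t=t_x\wedge T$,
\[
\E[\tilde Y_T(x)]=\E[\tilde Y_t(x)]\le e^{\gamma^2t/2}\,\E\bigl[V_+(z+\gamma B_{t+\ell}-\gamma^2(t+\ell))\bigr]\le Ce^z\sqrt{t_x+\ell}.
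\]
The right side is integrable in $x$. Therefore
\begin{equation}\label{eq-outside}
\E\int_{Q^+\setminus Q}\tilde Y_T\,dx\le o_\ell(1)|Q| ,
\end{equation}
where $o_\ell(1)\to0$ as $\ell\to\infty$ with the other parameters fixed.

\step4 Transport $(\tilde h,\tilde u)$ to each $Q_i^+$. Elsewhere on $\Sigma_\tau$, set $\mathbf h=-L^{d/2}/R$ and $\mathbf u=0$. For large $\tau$, the drift produced by the $i$-th control is supported in $Q_i^+$. Outside all these cubes, $\E[\tilde Y_T]=e^{-\gamma^2\ell/2}V(\mathbf h)\le0$.

Inside $Q_i^+$, the field $\tilde Z_T(x)$ converges in $L^2$ to its flat counterpart as $\tau\to\infty$. It is bounded above by a Gaussian variable plus a constant, and $V$ is bounded below. Hence $\E\int_{Q_i^+}\tilde Y_T\,dx$ converges to the flat value, uniformly in $i$. Inserting~\eqref{eq-nearopt}--\eqref{eq-outside} into~\eqref{eq-steer} gives
\[
\liminf_{\tau\to\infty}\frac{\ln\E[e^{-H^0}]}{|\Sigma_\tau|}\ge p(R,\ell)-C\eta-C_\eta R^{-1}-o_\ell(1).
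\]
Take the upper limit in $\ell$, then in $R$, and finally let $\eta\to0$.
\end{proof}

\section{Upper bound for the pressure}\label{sec-upper}

\begin{proof}[Proof of Proposition~\ref{prop-micro}: Upper bound]
Fix $\eta$, $R$ and a large integer $\ell_0$. By Fatou's lemma, it suffices to bound
\[
F\coloneqq\ln\E\Bigl[\exp\Bigl(-\int_{\Sigma_\tau}Y_T\,dx\Bigr)\Bigr]
\]
uniformly in $T\ge0$ and $c$. We may assume $F\ge0$. Choose a control $u$ with
\begin{equation}\label{eq-opt}
\E\int_{\Sigma_\tau}Y_T^u\,dx+\tfrac12\|u\|^2\le-F+1 .
\end{equation}
Then $\|u\|^2\le C|\Sigma_\tau|$ by~\eqref{eq-local}. Below, $Z$ and $Y$ denote the controlled processes, and $\langle f\rangle\coloneqq|\Sigma_\tau|^{-1}\E\int f\,dx$.

\step1 We select a scale at which the control is weak. Since $\int\langle u_t^2\rangle\,dt\le C$, there is an integer $\ell\in[\ell_0,2\ell_0]$ such that
\[
\int e^{-|t+\ell|/2}\langle u_t^2\rangle\,dt\le C/\ell_0 .
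\]
Put $L=e^\ell$. By~\eqref{eq-K}, the operators $K_t$ for $t\ge-\ell$, and $L^{2d}\nabla^{2d}K_t$ for $t\le-\ell$, have $L^2$ norm at most $CL^{d/2}e^{-|t+\ell|/2}$. The Cauchy--Schwarz inequality in $t$ then gives
\begin{equation}\label{eq-quiet}
\langle|Z_0-Z_{-\ell}|^2\rangle+\langle|L^{2d}\nabla^{2d}Z_{-\ell}|^2\rangle\le C\ell^2+CL^d/\ell_0\le CL^d/\ell_0 .
\end{equation}
The term $C\ell^2$ accounts for the uncontrolled field.

\step2 Tile $\Sigma_\tau$ as in \S\ref{sec-micro}. Call $Q_i$ \emph{good} if $\|Z_{-\ell}\circ\psi_i\|_L\le L^{d/2}/R$ on $Q$. Let $A$ be the complement of the union of the good cubes. This set is $\cF_{-\ell}$-measurable. We show that it contributes almost nothing.

For smooth $h$ and measurable $E\subset Q_i$ with $|E|\ge|Q_i|/R$, we have
\begin{equation}\label{eq-poincare}
\|h\circ\psi_i\|_L^2\le\frac{C_R}{|Q_i|}\Bigl(\int_{Q_i}|L^{2d}\nabla^{2d}h|^2\,dx+\int_Eh^2\,dx\Bigr).
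\end{equation}
To see this, rescale to $L=1$. On a flat cube, the Poincar\'e and Sobolev inequalities give a polynomial of degree less than $2d$ within $C_R\|\nabla^{2d}h\|_2$ of $h$ in $C^d$. The Remez inequality bounds any norm of such a polynomial by $C_R$ times its $L^2(E)$ norm. The same argument controls the full $H^{2d}$ norm, so the errors due to curvature are absorbed for large $\tau$.

Take $h=Z_{-\ell}$ and $E=\{x\in Q_i:|Z_0(x)|\le\ell_0\}$. On $E$ we have $|h|\le\ell_0+|Z_0-Z_{-\ell}|$. By~\eqref{eq-quiet}, \eqref{eq-poincare} and Markov's inequality, the bad cubes with $|E|\ge|Q_i|/R$ occupy an expected fraction at most $C_R/\ell_0$ of the volume. Consequently
\[
\langle\mathbf 1_A\mathbf 1_{|Z_0|\le\ell_0}\rangle\le C/R+C_R/\ell_0 .
\]
Now~\eqref{eq-local} gives $\E\int_AY_T\,dx\ge-\varepsilon|\Sigma_\tau|$, where
\[
\varepsilon\coloneqq C\eta+C_\eta\bigl(R^{-1}+C_R/\ell_0\bigr)+\sup_{|z|>\ell_0}g_\eta(z).
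\]

\step3 Let $H_{Q_i}(h)$ be the analogue of $H_Q(h)$ on $Q_i$. As $\tau\to\infty$, it converges in $L^1$ to $H_Q(h)$, uniformly in $i$ and in $\|h\|_L\le L^{d/2}/R$. For a finite time horizon this follows from the convergence of the kernels. The remainder is small uniformly in $\tau$, by the proof of~\eqref{eq-Lp}. Moreover $\E[e^{-2H_{Q_i}(h)}]\le e^{C|Q|}$, by~\eqref{eq-local} and~\eqref{eq-BD}. Hence, with the same uniformity,
\[
\ln\E\bigl[e^{-H_{Q_i}(h)}\bigr]\le|Q|\,p(R,\ell)+o(1).
\]
By Jensen's inequality this bound also holds with time horizon $T$. The conditional inequality in~\eqref{eq-BD} then shows that, on the event that $Q_i$ is good,
\[
\E\Bigl[\int_{Q_i}Y_T\,dx+\frac12\int_{-\ell}^T\!\int_{Q_i^+}u_t^2\,dx\,dt\Bigm|\cF_{-\ell}\Bigr]\ge-|Q|\,p(R,\ell)-o(1).
\]
The sets $Q_i^+$ are disjoint. Summing over the good cubes and using Step~2 and~\eqref{eq-opt}, we obtain
\[
\frac F{|\Sigma_\tau|}\le\sup_{\ell\ge\ell_0}p(R,\ell)+\varepsilon+o(1).
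\]
The error $o(1)$ is uniform in $T$ and $c$, since $\ell$ takes finitely many values. Let $\tau\to\infty$, $\ell_0\to\infty$, $R\to\infty$ and $\eta\to0$, in this order.
\end{proof}

\section{Proofs of the main theorems}\label{sec-proofs}

From now on $|\Sigma|=1$. We write $\cS_N\coloneqq\cS+\vartheta\ln N$.

\subsection{Proof of Theorem~\ref{thm-sanov}}
For $f\in C(\Sigma)$ and $c\in\R$, put
\[
U\coloneqq\cS_N-\mu(f),\qquad\mathsf m\coloneqq N^{-\theta}e^cM(\Sigma).
\]
A direct substitution in~\eqref{eq-H} gives
\begin{equation}\label{eq-canonical}
H_{N,c}^f\coloneqq H\Bigl(\frac{N^{1-\theta}e^{(1-\theta)f}}{1-\theta},\ c-(1-\theta)f\Bigr)=N\mathsf m\Bigl(U+\frac{\ln\mathsf m}{1-\theta}\Bigr).
\end{equation}
We first deduce a probabilistic form of the Donsker--Varadhan inequality.

\begin{lemma}\label{lem-DV}
There is a constant $A$ such that for all $N\ge1$ and $f\in C(\Sigma)$,
\[
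\Q\Bigl(\mu(f)>\ln\int e^f\,dx+\cS_N+A\Bigr)\le e^{-N}.
\]
\end{lemma}

\begin{proof}
Normalize $\int e^f=1$. Lemma~\ref{lem-stab} gives $\E[e^{-H^f_{N,c}}]\le e^{CN}$. On the event $\{U<-A,\ 1\le\mathsf m\le e\}$, we have $H^f_{N,c}\le-N(A-C)$. Since $M(\Sigma)^{\pm1}$ are integrable, outside an event of probability $e^{-2N}$ there is an integer $c$ with $|c|\le CN$ and $1\le\mathsf m\le e$. A union bound proves the claim under $\P$ for large $A$. As $\Q(\cdot)\le C\P(\cdot)^{1/2}$, the claim under $\Q$ follows on replacing $N$ by $CN$ and increasing $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sanov}]
Set $\Lambda_1\coloneqq\Lambda(1-\theta)^{-1/(1-\theta)}$ and $\mathfrak c\coloneqq1+\ln\Lambda_1$. It suffices to prove~\eqref{eq-sanov} for smooth $f$, normalized by $\Lambda_1\int e^f=1$. We must then show that $N^{-1}\ln\E_\Q[e^{-NU}]\to1$. By Proposition~\ref{prop-pressure}, for every $y\in\R$,
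\begin{equation}\label{eq-grand}
\lim_{N}\frac1N\ln\E\bigl[e^{-H^{f+y}_{N,0}}\bigr]=\lim_N\sup_c\frac1N\ln\E\bigl[e^{-H^{f+y}_{N,c}}\bigr]=e^y .
\end{equation}
Lemma~\ref{lem-DV} with $jN$ in place of $N$ gives $\Q(U<-C-\vartheta\ln j)\le e^{-jN}$ for $j\ge1$. Therefore
\begin{equation}\label{eq-apriori}
\E_\Q[e^{-2NU}]\le e^{CN}.
\end{equation}
The same holds under $\P$, which is the case $\alpha=0$.

\step1 We prove the upper bound. On $\{|U|\le N,\ |\ln M(\Sigma)|\le N^2\}$, there is $c\in N^{-2}\mathbb Z$ with $|c|\le2N^2$ and $|\ln\mathsf m|\le N^{-2}$. For this $c$ we have $|H^f_{N,c}-NU|\le C$. By~\eqref{eq-grand}, this event contributes at most $e^{N+o(N)}$ to $\E[e^{-NU}]$.

The event $\{U>N\}$ contributes at most one. The remaining event has probability at most $Ce^{-N^2}$, and is negligible by~\eqref{eq-apriori} and the Cauchy--Schwarz inequality. To pass from $\P$ to $\Q$, use~\eqref{eq-holder} with $F'=-\alpha\ln M(\Sigma)$.

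\step2 We prove the lower bound, with $c=0$. We have $H^{f+y}_{N,0}=H^f_{N,0}-Ny\mathsf m$. By~\eqref{eq-grand} and Chebyshev's inequality, $\mathsf m\to1$ in probability under the tilt by $e^{-H^f_{N,0}}$. On $\{|\mathsf m-1|\le\epsilon\}$, the density $d\Q/d\P$ is at least $e^{-o(N)}$, and~\eqref{eq-canonical} gives
\[
e^{-H^f_{N,0}}\le e^{C\epsilon N}\bigl(1+e^{-(1+\epsilon)NU}\bigr).
\]
Hence, for small $\epsilon$ and large $N$,
\[
e^{(1-C\epsilon)N}\le\E_\Q[e^{-(1+\epsilon)NU}]\le\E_\Q[e^{-NU}]^{1-\epsilon}\,\E_\Q[e^{-2NU}]^{\epsilon}.
\]
Using~\eqref{eq-apriori} and letting $\epsilon\to0$ completes the proof of~\eqref{eq-sanov}.

The probability measures on $\Sigma$ form a compact space. The map $f\mapsto\ln\int e^f$ is Gateaux differentiable, and its Legendre transform is $\Ent$. The large deviation principle follows from the abstract G\"artner--Ellis theorem~\cite[Corollary~4.6.14]{DZ98}.
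\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}\label{sec-kahler}
Let $\mathcal E^1$ be the set of $\omega$-plurisubharmonic ($\omega$-psh) functions $\varphi$ of full Monge--Amp\`ere mass, normalized by $\sup\varphi=-1$, with
\[
\en(\varphi)\coloneqq\int|\varphi|\MA(\varphi)<\infty .
\]
Note that $\en(\varphi)\ge1$. The measures of finite energy are those in $\MA(\mathcal E^1)$. We use four known results.

\begin{enumerate}[label=(K\arabic*),leftmargin=*]
\item A probability measure $\nu$ has finite energy if and only if $\mathcal E^1\subset L^1(\nu)$. Its potential $\varphi_\nu\in\mathcal E^1$ is then unique~\cite{GZ07}.
\item Uniformly in $\varphi\in\mathcal E^1$, we have $\int e^{|\varphi|/C}dx\le C$ by~\cite{Tia87}, and
\[
\int\exp\bigl(\en(\varphi)^{-1/n}|\varphi|^{1+1/n}/C\bigr)\,dx\le C
\]
by~\cite[Theorem~B]{DGL21}.
\item For some $\varsigma\in(0,1)$ and all $\nu,\nu'$ of finite energy~\cite[\S4.1]{BJ23},
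\[
|\cJ(\nu)-\cJ(\nu')|\le C\,I(\nu,\nu')^\varsigma\bigl(\en(\varphi_\nu)+\en(\varphi_{\nu'})\bigr)^{1-\varsigma}.
\]
\item The class $[\omega]$ contains a unique cscK metric if and only if $\cK(\nu)\ge\en(\varphi_\nu)/C-C$ for some $C$. In that case $\nu_*$ is the only minimizer of $\cK$ \cite{CC21,DR17,BDL20}.
\end{enumerate}

By (K2) and the entropy inequality, $\en(\varphi_\nu)\le C(1+\Ent(\nu))$. By (K3), $|\cJ(\nu)|\le C\en(\varphi_\nu)$. So the condition in (K4) is equivalent to
\begin{equation}\label{eq-coercive}
\cK\ge\delta_0\Ent-C\qquad\text{for some }\delta_0\in(0,1).
\end{equation}

Let $\cU_m$ be the convex set of $\omega$-psh functions with values in $[-m,0]$. The next lemma is a discretization of Demailly's approximation~\cite{Dem92}. It is proved in Appendix~\ref{app-net}.

\begin{lemma}\label{lem-net}
For each integer $m\ge2$ there are a finite set $\cN_m\subset C(\Sigma)$ with $\ln\#\cN_m\le m^C$, and a map $u\mapsto u_m$ from $\cU_m$ to $\cN_m$, such that
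\[
u\le u_m,\qquad\int e^{m(u_m-u)}\,dx\le m^C .
\]
For each bounded $\omega$-psh $u\le0$, we have $u_m\to u$ boundedly and at every point.
\end{lemma}

Let $\mathcal T_m$ be the set of functions $j(f_1-f_2)$, where $j\in\{0,\dots,m\}$ and $f_1,f_2\in\bigcup_{i\le m}\cN_i$. For $s\in\R$, let $\cC_s$ be the set of probability measures $\nu$ such that
\[
\nu(f)\le\ln\int e^f\,dx+s+A_0\ln m\qquad\text{for all }m\ge2,\ f\in\mathcal T_m .
\]
This set is compact and contains $\{\Ent\le s\}$. Testing with $f=0$ shows that it is empty for $s<-A_0\ln2$.

We have $\ln\#\mathcal T_m\le m^C$. Apply Lemma~\ref{lem-DV} to each $f\in\mathcal T_m$, with $Nm^{C'}$ in place of $N$ for a large $C'$. A union bound shows that we can fix the constant $A_0$ so that
\begin{equation}\label{eq-inC}
\Q(\mu\notin\cC_{\cS_N})\le e^{-N}\qquad\text{for all }N\ge1 .
\end{equation}
Thus $\cC_s$ contains singular measures. For pluripotential theory, it nevertheless behaves like a sublevel set of the entropy.

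\begin{lemma}\label{lem-C}
Let $s\ge2$.
\begin{enumerate}[label=(\alph*)]
\item Every measure in $\cC_s$ has finite energy. If $\nu^j\to\nu$ weakly in $\cC_s$, then $I(\nu^j,\nu)\to0$ and $\cJ(\nu^j)\to\cJ(\nu)$.
\item For every $\nu\in\cC_s$ there is $\nu'$ with $\Ent(\nu')\le s+C\ln s$ and $|\cJ(\nu)-\cJ(\nu')|\le C$. The constant $C$ does not depend on $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\nu\in\cC_s$ and an integer $m\ge s$. Write $s_m\coloneqq s+\ln m$.

\step1 Let $u\in\cU_m$. The function $m(u_m-u_{2m})$ belongs to $\mathcal T_{2m}$ and is at most $m(u_m-u)$. Hence $\nu(u_m-u_{2m})\le Cs_m/m$. Summing over $m,2m,4m,\dots$ gives
\begin{equation}\label{eq-chain}
0\le\nu(u_m-u)\le Cs_m/m .
\end{equation}

\step2 Let $f=m(u-w)$ with $u,w\in\cU_m$, so that $|f|\le m^2$. Put $m'=m^4$ and $f'=m(u_{m'}-w_{m'})\in\mathcal T_{m'}$. By~\eqref{eq-chain},
\[
\nu(f)\le\nu(f')+m\,\nu(w_{m'}-w)\le\nu(f')+C .
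\]
Also $f'\le f+m(u_{m'}-u)$. H\"older's inequality with exponents $(1-m^{-3})^{-1}$ and $m^3$, together with Lemma~\ref{lem-net}, gives $\ln\int e^{f'}\le\ln\int e^f+C$. Therefore
\[
\nu(f)-\ln\int e^f\,dx\le s+C\ln m .
\]

The left side is the minimum of $(\nu-\nu')(f)+\Ent(\nu')$ over probability measures $\nu'$ with density at most $e^{2m^2}$. These measures form a compact convex set. The expression is convex and lower semicontinuous in $\nu'$, and affine in $f$, which ranges over a convex set. The minimax theorem provides a single $\nu_m$ for which it is at most $s+C\ln m$ for all such $f$. Taking $f=0$ and $f=\pm mu$, we get
\begin{equation}\label{eq-minimax}
\Ent(\nu_m)\le s+C\ln m,\qquad\sup_{u\in\cU_m}|(\nu-\nu_m)(u)|\le Cs_m/m .
\end{equation}

\step3 Let $\varphi\in\mathcal E^1$ and $\varphi^{(m)}\coloneqq\max(\varphi,-m)\in\cU_m$. We have $\varphi^{(m)}-\varphi\le m^{-1/n}|\varphi|^{1+1/n}$. Put $\epsilon_m\coloneqq s_mm^{-1/n}$. By (K2) and the entropy inequality, the integrals of $\varphi^{(m)}-\varphi$ against $\nu_m$ and $\nu_{2m}$ are at most $C\epsilon_m\en(\varphi)$.

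By~\eqref{eq-minimax} at level $2m$, it follows that $\nu(\varphi^{(m)}-\varphi^{(2m)})\le C\epsilon_m\en(\varphi)$. Another dyadic sum gives
\begin{equation}\label{eq-tail}
\nu(\varphi^{(m)}-\varphi)\le C\epsilon_m\en(\varphi).
\end{equation}
So $\nu$ has finite energy, by (K1). Define
\[
\|\nu-\nu'\|_*\coloneqq\sup_{\varphi\in\mathcal E^1}\frac{|(\nu-\nu')(\varphi)|}{\en(\varphi)} .
\]
We have shown that $\|\nu-\nu_m\|_*\le C\epsilon_m$.

\step4 Take $m=\lceil s^{A_1}\rceil$, where the constant $A_1$ is so large that $\|\nu-\nu_m\|_*\le\frac12$ and $\epsilon_m^\varsigma s_m\le C$ for all $s\ge2$. By (K2), $\nu_m(|\varphi|)\le Cs_m$ for every $\varphi\in\mathcal E^1$. Hence $\en(\varphi_{\nu_m})\le Cs_m$. Likewise
\[
\en(\varphi_\nu)=\nu(|\varphi_\nu|)\le Cs_m+\tfrac12\en(\varphi_\nu),
\]
so $\en(\varphi_\nu)\le Cs_m$. Directly from the definitions,
\begin{equation}\label{eq-I}
I(\nu,\nu')\le\|\nu-\nu'\|_*\bigl(\en(\varphi_\nu)+\en(\varphi_{\nu'})\bigr).
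\end{equation}
Now (K3) and~\eqref{eq-minimax} give (b), with $\nu'=\nu_m$.

For $\nu,\nu'\in\cC_s$ and any $m\ge s$, the estimates~\eqref{eq-chain} and~\eqref{eq-tail} give
\[
\|\nu-\nu'\|_*\le C\epsilon_m+\max_{f\in\cN_m}|(\nu-\nu')(f)| .
\]
So weak convergence in $\cC_s$ implies convergence in $\|\cdot\|_*$. The energies are bounded on $\cC_s$, and (a) follows from~\eqref{eq-I} and (K3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By~\eqref{eq-inC} and Lemma~\ref{lem-C}(a), the measure $\mu$ has finite energy a.s.

\step1 We prove exponential tightness. Let $\beta\ge1$, and let $j_*$ be the least integer $j\ge1$ with $\mu\in\cC_{\cS_{j\beta}}$. By~\eqref{eq-inC}, $\Q(j_*>j)\le e^{-j\beta}$. Hence $\E_\Q[j_*^{\vartheta\beta}]\le e^{C\beta}$.

Put $s_*\coloneqq\max(2,\cS_{j_*\beta})$, so that $\mu\in\cC_{s_*}$. Since $\cS_{j_*\beta}\ge-A_0\ln2$, we have
\[
\cS_\beta\ge s_*-C-\vartheta\ln j_* .
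\]
Lemma~\ref{lem-C}(b) and~\eqref{eq-coercive} give
\[
\cJ(\mu)\ge-(1-\delta_0)(s_*+C\ln s_*)-C\ge-(1-\delta_0/2)s_*-C .
\]
If $\mu\notin\cC_s$, then $s_*>s$. Thus for every $s$,
\begin{align}
\E_\Q\bigl[e^{-\beta\cS_\beta};\,\mu\notin\cC_s\bigr]&\le e^{-\beta(s-C)},\label{eq-tight1}\\
\E_\Q\bigl[e^{-\beta(\cS_\beta+\cJ(\mu))};\,\mu\notin\cC_s\bigr]&\le e^{-\beta(\delta_0s/2-C)}.\label{eq-tight2}
\end{align}
Choosing $s$ with $\cC_s=\emptyset$ shows that $\mathcal Z_\beta<\infty$ for $\beta\ge1$. H\"older's inequality covers $\beta<1$.

\step2 For a Borel set $B$ of measures, put
\[
\zeta_\beta(B)\coloneqq\frac1\beta\ln\E_\Q\bigl[e^{-\beta(\cS_\beta+\cJ(\mu))};\,\mu\in B\bigr]-\mathfrak c .
\]
Let $B$ be closed. The functional $\cJ$ is continuous on the compact set $B\cap\cC_s$. Theorem~\ref{thm-sanov} and Varadhan's lemma give $\limsup\zeta_\beta(B\cap\cC_s)\le-\inf_B\cK$. Letting $s\to\infty$ in~\eqref{eq-tight2}, we obtain
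\[
\limsup_{\beta\to\infty}\zeta_\beta(B)\le-\inf_B\cK .
\]

Let $B$ be open, let $\nu\in B$ have finite entropy, and let $\epsilon>0$. Take $s$ much larger than $\Ent(\nu)$. Choose an open set $O$ with $\nu\in O\subset B$ and $\cJ\le\cJ(\nu)+\epsilon$ on $O\cap\cC_s$. By Theorem~\ref{thm-sanov} and~\eqref{eq-tight1},
\[
\E_\Q\bigl[e^{-\beta\cS_\beta};\,\mu\in O\cap\cC_s\bigr]\ge e^{\beta(\mathfrak c-\Ent(\nu)-o(1))}.
\]
It follows that
\begin{equation}\label{eq-open}
\liminf_{\beta\to\infty}\zeta_\beta(B)\ge-\inf_B\cK .
\end{equation}

\step3 Taking for $B$ the whole space gives (iii). The two bounds then give the large deviation principle in (i). The sublevel sets of $\cK$ are compact: by~\eqref{eq-coercive} each lies in some $\cC_s$, where $\cK$ is lower semicontinuous.

Since $\nu_*$ is the only minimizer, $\mu\to\nu_*$ in probability. For large $s$, \eqref{eq-tight2} and (iii) give $\Q_\beta(\mu\in\cC_s)\to1$. Lemma~\ref{lem-C}(a) then completes the proof of (ii).
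\end{proof}

\begin{proof}[Proof of Remark~\ref{rmk-converse}]
If~\eqref{eq-coercive} holds, it also holds for $\Ent+p\cJ=p\cK-(p-1)\Ent$ when $p$ is close to one. Step~1 above, with $p\cJ$ in place of $\cJ$, gives the stated bound.

Conversely, neither the finiteness of the energy of $\mu$ nor the proof of~\eqref{eq-open} uses coercivity. So the stated bound implies $\Ent+p\cJ\ge-C$. This means that $\cK\ge(1-1/p)\Ent-C$, and (K4) applies.
\end{proof}

\appendix

\section{Proofs of the analytic lemmas}

\subsection{Proof of Lemma~\ref{lem-fields}}\label{app-fields}

\step1 We compute symbols. In a chart, the kernel of $K^{(r)}K^{(r)*}$ is a function of $(x,(x-y)/r,r)$ that is smooth up to $r=0$ and compactly supported in the second variable. Its symbol is therefore
\[
r^d\bigl[\hat k(r|\xi|_x)^2+r\,\rho(x,r\xi,r)\bigr],
\]
where $|\cdot|_x$ is the Riemannian norm and $\rho$ is Schwartz in its second variable, uniformly with all derivatives.

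Integrate over $r=r_s$ for $s>t$. We find that $e^{dt}G_{>t}$ is a semiclassical pseudodifferential operator of order $-d$, with parameter $e^{-t}$ and bounded symbol seminorms. Since $\hat k(0)>0$, its symbol is at least $C^{-1}(1+e^{-2t}|\xi|^2)^{-d/2}$, up to a relative error $O(e^{-t})$. G\aa rding's inequality~\cite{Zwo12} gives
\begin{equation}\label{eq-garding}
G_{>t}\ge C^{-1}(e^{2t}-\Delta)^{-d/2}
\end{equation}
for large $t$. By monotonicity in $t$, this holds for all $t\ge0$.

Thus $G_{>t}$ is elliptic, self-adjoint and injective, hence an automorphism of $C^\infty(\Sigma)$. In (b), we have $\int\|u_s\|_2^2\,ds=\langle\phi,G_{>t}^{-1}\phi\rangle$, and~\eqref{eq-garding} gives the stated bound.

\step2 We construct $X^+$. Let $\Pi_s\coloneqq K^{(r)}K^{(r)*}$ with $r=e^{-s}$. For a large fixed $s_0$ and $\epsilon\ge0$, put
\[
G_\epsilon\coloneqq\int_{s_0}^\infty e^{-\epsilon s}\,\Pi_s\,ds .
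\]
As in Step~1, $G_\epsilon\in\Psi^{-d-\epsilon}$, and it is comparable to $(1-\Delta)^{-(d+\epsilon)/2}$ as a quadratic form. Plancherel's identity gives $\int_0^\infty r^{d-1}\hat k(r)^2\,dr=c_d$. Hence $G-G_0\in\Psi^{-d-\delta}$, and
\[
G\le G^+\coloneqq G_0+AG_\delta
\]
for a large constant $A$.

\step3 We construct $X^-$. For integers $j\ge s_0$, set
\[
G_j^-\coloneqq\int_j^\infty\bigl(1-e^{-\delta(s-j)/2}\bigr)\Pi_s\,ds,\qquad A_j\coloneqq G_0-G_j^- .
\]
The operators $A_j$ increase to $G_0$, and $A_j\ge G_{\delta/2}$. We claim that $G\ge G_j^-$ for some $j$.

Suppose not. Then there are unit vectors $f_j$ in $\mathcal H\coloneqq H^{-d/2-\delta/4}(\Sigma)$ with
\[
\langle f_j,(G-G_0+A_j)f_j\rangle<0 .
\]
Let $f$ be a weak limit point. The form $G-G_0$ is compact on $\mathcal H$, and $G_{\delta/2}$ is coercive there. So $\langle f,(G-G_0)f\rangle<0$, and in particular $f\ne0$.

By monotonicity and weak lower semicontinuity, $\langle f,(G-G_0+A_i)f\rangle\le0$ for each $i$. Letting $i\to\infty$ gives $\int_{s_0}^\infty\langle f,\Pi_sf\rangle\,ds<\infty$. Testing against functions $G_0\phi$ and using the Cauchy--Schwarz inequality, we get $f\in H^{-d/2}$. The limiting inequality now reads $\langle f,Gf\rangle\le0$, which contradicts positive definiteness. This proves the claim.

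\step4 Both $G^+$ and $G_j^-$ have the form $\int w(s)\Pi_s\,ds$, where $w>0$ on an open half-line and $w-1$ is integrable there. The time change $dt=w(s)\,ds$ shows that they are covariances of $\star$-fields. The differences $G^+-G$ and $G-G_j^-$ are nonnegative operators in $\Psi^{-d-\delta/2}$. Their kernels are H\"older continuous, so they are covariances of continuous Gaussian fields. \qed

\subsection{Proof of Lemma~\ref{lem-net}}\label{app-net}

Cover $\Sigma$ by finitely many coordinate balls $B_1$ such that $\omega=i\partial\bar\partial\rho$, with $\rho$ smooth, on the concentric ball $B_4$. We first work in one ball. For $u\in\cU_m$, the function $\psi\coloneqq u+\rho$ is plurisubharmonic, and $-m-C\le\psi\le C$ on $B_3$. Let $\mathsf B(z,w)$ be the Bergman kernel of the holomorphic functions in $L^2(B_3,e^{-m\psi})$. The Ohsawa--Takegoshi theorem and the mean value inequality give~\cite[Proposition~3.1]{Dem92}
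\begin{equation}\label{eq-demailly}
C^{-1}e^{m\psi(z)}\le\mathsf B(z,z)\le Cr^{-2n}\exp\Bigl(m\sup_{B(z,r)}\psi\Bigr),\qquad z\in B_2,\quad 0<r<1 .
\end{equation}

\step1 The integral $\int_{B_1}\mathsf B(z,z)e^{-m\psi}$ is the trace of the quadratic form $F\mapsto\int_{B_1}|F|^2e^{-m\psi}$ on the Bergman space. The eigenvalues of this form are at most one. The functions vanishing to order $j$ at the origin form a subspace of codimension at most $j^n$. On this subspace the form is at most $e^{Cm^2}9^{-j}$, by comparison with the unweighted norms. The min-max principle gives
\begin{equation}\label{eq-trace}
\int_{B_1}\mathsf B(z,z)e^{-m\psi}\le Cm^{2n}.
\end{equation}

\step2 The function $\mathsf B(z,\bar w)$ is holomorphic on $B_2\times B_2$. By~\eqref{eq-demailly}, it is bounded there by $e^{Cm}$, while $\mathsf B(z,z)\ge e^{-Cm^2}$. Truncate its Taylor series at degree $C'm^2$, round the coefficients to precision $e^{-C''m^2}$, restrict to $w=\bar z$, and take twice the real part. For suitable constants, the resulting polynomial $\tilde{\mathsf B}$ satisfies
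\[
\mathsf B(z,z)\le\tilde{\mathsf B}(z)\le3\,\mathsf B(z,z)\qquad\text{on }B_1 .
\]
As $u$ varies in $\cU_m$, at most $\exp(m^C)$ polynomials arise.

\step3 In the $i$-th ball put $u_{m,i}\coloneqq m^{-1}\ln(C\tilde{\mathsf B})-\rho$, with the constant $C$ of~\eqref{eq-demailly}. Then $u_{m,i}\ge u$. By~\eqref{eq-demailly} and the upper semicontinuity of $u$, we have $u_{m,i}\to u$ boundedly and at every point.

Let $(\chi_i)$ be a partition of unity subordinate to the balls, and set $u_m\coloneqq\sum_i\chi_iu_{m,i}$. By convexity and~\eqref{eq-trace},
\[
\int e^{m(u_m-u)}\,dx\le\sum_i\int\chi_ie^{m(u_{m,i}-u)}\,dx\le Cm^{2n}.
\]
The set $\cN_m$ of all functions $u_m$ has the required properties. \qed

\end{document}
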